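\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fN}{\mathfrak N}
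\newcommand{\fh}{\mathfrak h}
\newcommand{\sg}{\mathsf g}
\newcommand{\bj}{\mathbf j}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}

\title{Affine nil-Hecke algebras and quantum cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gonz\'alez, Mak and Pomerleano showed that the affine nil-Hecke algebra of a compact connected Lie group $G$ acts on the equivariant quantum cohomology, with field coefficients, of a closed monotone Hamiltonian $G$-manifold. We construct such an action for every closed Hamiltonian $G$-manifold and in every complex oriented cohomology theory, in particular over the integers and in complex cobordism. The same holds for the spherical algebra, with no primes inverted. The action commutes with a flat quantum connection whose Leibniz rule is governed by the formal group law. These statements follow from a gluing formula for families of Seidel spaces. We also show that natural shift operators for such families exist only if the cohomology theory is complex orientable.
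\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold with a Hamiltonian action of a compact connected Lie group $G$, and let $T$ be a maximal torus. For a closed subgroup $K\subset G$ put $\hat K=S^1\times K$. The extra circle rotates loops and acts trivially on $M$. Counting holomorphic sections of $M$-bundles over the sphere attaches a \emph{shift operator} to each cocharacter of $T$ \cite{Sei,OP,Iri,LJ}. Gonz\'alez, Mak and Pomerleano \cite[Theorems 1.1 and 1.2]{GMP} extended these operators to an action of the affine nil-Hecke algebra $\hat H_*^{\hat T}(LG/T)$ on $QH^*_{\hat T}(M)$, which commutes with the quantum connection in the direction of $c_1$. They assume that $M$ is monotone, and they use ordinary cohomology over a field. In characteristic zero they deduce an action of the spherical algebra $\hat H_*^{\hat G}(LG/G)$ on $QH^*_{\hat G}(M)$.

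This paper has two aims:
\begin{itemize}
\item to construct these actions with no assumption on $M$;
\item to determine the cohomology theories in which shift operators exist.
\end{itemize}

Let $\omega_G\in H^2_G(M;\R)$ be the class defined by $\omega$ and a moment map, and let $c_1^G$ be the equivariant first Chern class. For a multiplicative cohomology theory $E$, the homogeneous elements of $QE^*(Y)$ are the homogeneous sums
\[
\sum_{A\in H_2^G(M;\Z)}x_Aq^A,\qquad x_A\in E^*(Y),\qquad \deg q^A=2c_1^G(A),
\]
which have, for each $c$, only finitely many non-zero terms with $\omega_G(A)\le c$. We put $\Lambda=QE^*(pt)$, and we define $QE^*_{\hat K}(M)$ in the same way from Borel equivariant cohomology. If $E$ is complex oriented, the semi-infinite homology $\hat E_*^{\hat K}(LG/K)$ is an algebra under convolution (\S\ref{ss:semi}). Our first result is the following.

\begin{thm}[see Theorem \ref{t:module} and Proposition \ref{p:compare}]\label{t:A}
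Let $M$ be any closed Hamiltonian $G$-manifold, $E$ any complex oriented cohomology theory, and $K\subset G$ any closed subgroup. Virtual counts of holomorphic sections define a unital, graded, $\Lambda$-linear module action
\[
\cS:\hat E_*^{\hat K}(LG/K)\otimes QE^*_{\hat K}(M)\to QE^*_{\hat K}(M)
\]
such that $\cS(\beta\cdot\alpha,-)=\beta\cdot\cS(\alpha,-)$ for $\beta\in E^*_{\hat K}(pt)$. If $M$ is monotone, $K=T$ and $E$ is ordinary cohomology over a field, it specializes to the action of \cite{GMP}.
\end{thm}

For example, $E$ can be cohomology with coefficients in any commutative ring, complex $K$-theory, or complex cobordism $MU$. The case $K=T$ concerns the affine nil-Hecke algebra of $E$. The case $K=G$ concerns the spherical algebra, and the order of the Weyl group need not be invertible.

Our second result constructs a quantum connection in the same generality. Write $+_E$ for the formal group law of $E$, $[m]_E$ for its $m$-series, and $u\in E^2_{S^1}(pt)$ for the loop rotation parameter.

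\begin{thm}[see \S\ref{ss:connection} and Proposition \ref{p:compare}]\label{t:B}
Each $G$-equivariant complex line bundle $L$ on $M$ determines an $E^*_{\hat K}(pt)$-linear operator $\nabla_L$ on $QE^*_{\hat K}(M)$. It sends $x\in E^*_{\hat K}(M)$ to $c_1(L)x$ plus terms with $\omega_G(A)>0$, and
\[
[\nabla_L,\nabla_{L'}]=0,\qquad \nabla_{L\otimes L'}=\nabla_L+_E\nabla_{L'},\qquad
\nabla_L\,q^A=q^A\big(\nabla_L+_E[L\cdot A]_E(u)\big).
\]
Every $\cS(\alpha,-)$ commutes with every $\nabla_L$. For rational cohomology with its usual virtual class, $\nabla_L$ is the usual quantum connection in the direction $c_1(L)$.
\end{thm}

The proof of the module property in \cite{GMP} restricts to the fixed locus and so reduces to the abelian case. We cannot follow this route. Restriction to the fixed locus need not be injective, as the rotation of $S^2$ with weight $p$ shows over $\mathbb F_p$. Moreover, the counts of sections do not themselves define an action, since the trivial bundle need not give the identity (Example \ref{e:P1}).

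We argue instead with families of $G$-bundles $\cP$ on the sphere, in which the sphere is allowed to rotate. Counting sections gives an operator $\cC_{\cP}$ from the cohomology of the associated $M$-bundle $P_0$ at one pole to that of the $M$-bundle $P_\infty$ at the other. Let $\sg$ be this operator for a family which is constant along the sphere. The main step is the gluing formula
\begin{equation}\label{eq:glue}
\cC_{\cP'\#\cP}=\cC_{\cP'}\circ\sg^{-1}\circ\cC_{\cP}.
\end{equation}
The formal group law does not appear in it: all corrections from bubbling in the neck are absorbed by $\sg^{-1}$. Thus $S_{\cP}=\sg^{-1}\cC_{\cP}$ is multiplicative. For these operators our hypothesis on $E$ cannot be weakened.

\begin{thm}[see \S\ref{s:sharp}]\label{t:C}
A homotopy commutative ring spectrum $E$ is complex orientable if and only if, for all $G$ and $M$, there are graded isomorphisms $S_{\cP}:QE^*(P_0)\to QE^*(P_\infty)$, one for each family $\cP$, which commute with pull-back of families.
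\end{thm}

The counts require a choice of virtual class (Definition \ref{d:vc}), and Theorems \ref{t:A} and \ref{t:B} hold for each choice. We do not claim that different choices give the same operators in general.

\subsection{Related constructions}

Sections parametrized by cycles of loops were first counted by Savelyev \cite{Sav}. Apart from \cite{GMP}, the closest results are those of Chan--Chan--Lam \cite{CCL} and Chan--Chan--Chow--Lam \cite{CCCL}. They construct actions of the spherical and Iwahori algebras for smooth semiprojective varieties, in cohomology with complex coefficients. They allow bulk parameters, non-compact targets and matter, which we do not treat; see also \cite{GMP2} for symplectic cohomology. Counts of sections in generalized cohomology are used in \cite{AMS21,AB} to split the cohomology of Hamiltonian fibrations. Bai and Xu \cite{BX26} construct an invertible Seidel map over $\Z$ by Floer theory.

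The operator $\sg^{-1}$ is modelled on the inverse quantum metric of Givental and Lee \cite{Giv00,Lee} and on the gluing operator of \cite{Oko}, both in $K$-theory. Quantum products in $K(n)$-local theories, with corrections expressed through the formal group law, appear in \cite{AMS23,BHL}. Our proof of \eqref{eq:glue} uses the chains of spheres from Li's expanded degenerations \cite{Li}. The line bundles which define $\nabla_L$ come from Givental's map from the graph space to the space of quasimaps \cite{Giv96}; compare the difference operators of \cite{IMT}.

Virtual classes in $MU$ were first constructed by Abouzaid and Bai \cite{AB}. They resolve the zero sets of the polynomial perturbations of Fukaya--Ono, Parker and Bai--Xu (see \cite{BX22}). Their algorithms do not commute with products, so we cannot quote their result. As a tool, \S\ref{ss:MU} gives a self-contained variant of their idea with the properties that we need.

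\subsection{Organization of the paper}

Section \ref{s:top} treats the convolution algebra and virtual classes. Section \ref{s:shift} defines the shift operators. Section \ref{s:prop} proves the gluing formula and deduces Theorems \ref{t:A} and \ref{t:B}. Section \ref{s:sharp} proves Theorem \ref{t:C}.

\section{Topology background}\label{s:top}

Until Section \ref{s:sharp}, $E$ is a homotopy commutative ring spectrum with a complex orientation, that is, with a map of ring spectra $MU\to E$. A \emph{$U$-manifold} is a closed, even-dimensional, stably complex manifold. We use Poincar\'e duality and Gysin maps $\rho_!$ for these, together with base change and the projection formula.

\subsection{Semi-infinite homology and convolution product}\label{ss:semi}

Every finite $\hat K$-complex is an equivariant retract of a $U$-manifold with $\hat K$-action. Indeed, it is a neighborhood retract in a unitary representation, and one can double a smooth invariant neighborhood.

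A \emph{test pair} $(X,Q)$ is a $U$-manifold $X$ with a principal $\hat K$-bundle $Q$. For a $\hat K$-space $N$ put $N_Q=Q\times_{\hat K}N$. An element of $E^*_{\hat K}(N)$ is a collection of classes $a_Q\in E^*(N_Q)$, compatible with pull-back of test pairs. By the retraction property for the trivial group, this is the inverse limit over the finite approximations of the Borel construction.

The semi-infinite homology of \cite[\S2]{GMP} is defined first for finite complexes and then by direct limits. For a $U$-manifold it is Poincar\'e dual to equivariant cohomology. By the retraction property we can therefore take as its definition
\[
\hat E_*^{\hat K}(LG/K)=\varinjlim_{f:N\to LG/K}E_{\hat K}^{\dim N-*}(N),
\]
where $N$ runs over $U$-manifolds with $\hat K$-action and $f$ is equivariant. Thus classes are represented by \emph{cycles} $(N,f,a)$, and $(N,f,a)=(N',f',\rho_!a)$ whenever $\rho:N\to N'$ is equivariant and $f'\rho$ is equivariantly homotopic to $f$.

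Write $LG/K=(S^1\ltimes LG)/\hat K$, and let $\hat N\to N$ be the pull-back of the principal $\hat K$-bundle $S^1\ltimes LG$. A test pair $(X,Q)$ gives a new test pair $(N_Q,Q^f)$ with $Q^f=Q\times_{\hat K}\hat N$. The convolution of $(N_1,f_1,a_1)$ and $(N_2,f_2,a_2)$ is the manifold $N_{12}=\hat N_1\times_{\hat K}N_2$, mapped to $LG/K$ by multiplication, with the class $a_{12}$ given by
\begin{equation}\label{eq:conv}
(N_{12})_Q=(N_2)_{Q^{f_1}},\qquad (a_{12})_Q=(a_1)_Q\cdot(a_2)_{Q^{f_1}}.
\end{equation}
This is the K\"unneth map followed by multiplication, as in \cite[\S2.2]{GMP}. The unit is the base point.

\subsection{Virtual classes}\label{ss:vc}

A \emph{chart} $\KK=(\cU,\cE,s)$ consists of an orbifold $\cU$ which is the quotient of a smooth manifold by a compact Lie group, a real vector bundle $\cE$, a continuous section $s$ with compact zero set, and a stable complex structure on $T\cU-\cE$. The rank $D$ of $T\cU-\cE$ is even. We write $|\cU|$ for the coarse space and call the points with trivial stabilizer \emph{free}. There are three moves on charts: shrinking $\cU$ around the zero set; a homotopy of $s$ with compact total zero set; and stabilization by a real vector bundle $\nu$, which replaces $\KK$ by $(\nu,\cE\oplus\nu,s\oplus\mathrm{taut})$. Here and below we omit pull-backs from the notation.

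\begin{defn}\label{d:vc}
A \emph{virtual class} assigns an element $[\KK]\in E_D(|\cU|)$ to each chart, so that the following hold.
\begin{enumerate}[label=(V\arabic*)]
\item It is preserved by isomorphisms and by the three moves, and it is additive under disjoint unions.
\item $[\KK_1\times\KK_2]=[\KK_1]\times[\KK_2]$.
\item If a closed set $C\subset|\cU|$ consists of free points, the image of $[\KK]$ in $E_D(|\cU|,|\cU|\setminus C)$ is the localized Euler class of $s$ on the manifold of free points.
\item If $O\subset|\cU|$ is open and $\phi:O\to\C^m$ has zero set closed in $|\cU|$, then $[\,\cU|_O,\cE\oplus\C^m,s\oplus\phi]$ is the cap product of $[\KK]$ with the pull-back under $\phi$ of the Thom class.
\end{enumerate}
\end{defn}

For $E=H\Q$, the Thom class of $\cE$ capped with the orbifold fundamental class is an example. We call it the usual virtual class. We record three consequences of the definition.

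First, by (V1) and the tubular neighborhood theorem, a smooth transverse component of $s$ can be solved: we may delete it and replace $\cU$ by its zero set. It follows that the class is constant in a smooth family of charts over an interval with proper zero set. To see this, add to the total space the equation which fixes the parameter, and vary that equation.

Second, a map $\theta$ from the coarse zero set to a manifold $X$ extends to a neighborhood, uniquely up to homotopy and shrinking. So $\theta_*[\KK]\in E_D(X)$ is defined.

Third, let $i:X'\to X$ be a smooth map of $U$-manifolds. The fiber product $\KK\times_XX'$ is the open part of $\KK\times X'$ on which $\theta(y)$ is close to $i(x')$, with the extra equation $\exp_{i(x')}^{-1}\theta(y)=0$. Then
\begin{equation}\label{eq:gysin}
\text{the image of $[\KK\times_XX']$ in $E_*(X')$ is the Gysin pull-back of $\theta_*[\KK]$.}
\end{equation}
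Indeed, embed $X$ in $\C^m$ with normal bundle $\nu$ and stabilize by $i^*\nu$. The extra equation now takes values in $\C^m$, and $i^*\nu$ is open in the $U$-manifold $X''=S(i^*\nu\oplus\R)$. By (V2) and (V4), the image is obtained from $\theta_*[\KK]\times[X'']$ by capping with the Thom class of $X'\subset X\times X''$. This operation sends $b\cap[X]$ to $i^*b\cap[X']$.

\subsection{A virtual class in complex cobordism}\label{ss:MU}

\begin{prop}\label{p:MU}
There is a virtual class for $MU$, and hence for every complex oriented $E$.
\end{prop}

Only this statement is used later. We begin with the resolution of singularities that enters its proof. A \emph{variety} is a reduced, separated, locally equidimensional scheme of finite type over $\C$.

\begin{lem}\label{l:res}
One can assign to each variety $Z$ a resolution $\tilde Z\to Z$, which is an isomorphism over the smooth locus, compatibly with smooth base change and with products.
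\end{lem}

\begin{proof}
By \cite[Theorem 1.2.1]{Tem}, each variety has a sequence of blow-ups with centers over the singular locus and smooth last term, which is \emph{functorial}: it commutes with smooth base change up to omission of empty blow-ups. The function $\kappa(z)=\dim T_zZ-\dim_zZ$ is upper semicontinuous, invariant under smooth maps and additive in products. It vanishes exactly at the smooth points.

By induction on $k$ we construct functorial resolving sequences for varieties with $\kappa\le k$. Their centers lie over the singular locus but need not be smooth. They will have the following property. If $\kappa\le k$ on a non-empty product $X\times Y$, then the $i$th term of the sequence for $X\sqcup Y\sqcup(X\times Y)$ is $X_i\sqcup Y_i\sqcup(X_i\times Y_i)$, and the ideals of its centers have the form $I_i$, $J_i$, $I_iJ_i$. Note that blowing up $I_iJ_i$ gives the product of the two blow-ups.

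For $k=0$ take the empty sequence. For $k>0$, take the sequence already constructed for the open set $Z^\circ=\{\kappa<k\}$. Extend it over $Z$ by blowing up, at each step, the scheme-theoretic closure of the center. Then append the sequence of \cite{Tem} for the resulting variety. This is functorial, because scheme-theoretic closure commutes with flat base change. It agrees with the previous sequence if $Z=Z^\circ$.

If $X$ or $Y$ is smooth, the product property follows from functoriality. Otherwise $\kappa<k$ on both factors. The set $(X\times Y)^\circ$ is covered by the open products $\{\kappa\le a\}\times\{\kappa\le b\}$ with $a+b=k-1$. By induction and functoriality, the center over $(X\times Y)^\circ$ therefore has ideal $I_iJ_i$. On $X_i\times Y_i$ we have $I_iJ_i=I_i\cap J_i$, so $V(I_iJ_i)$ is the scheme-theoretic union of $V(I_i)\times Y_i$ and $X_i\times V(J_i)$. Since $Y_i$ is reduced, $V(I_i)\times Y^{\mathrm{sm}}$ is schematically dense in the first piece, and it lies over $(X\times Y)^\circ$. The same applies to the second piece. So the closure of the center is $V(I_iJ_i)$. After these steps all three varieties are smooth, and nothing is appended.
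\end{proof}

A \emph{model} is a stack $\cY=[Y/H_\C]$, where $H$ is a compact Lie group and $Y$ is a smooth affine $H_\C$-variety with finite stabilizers. It is a complex orbifold with coarse space $|\cY|=\operatorname{Spec}\C[Y]^{H}$. Let $F$ be an algebraic vector bundle on $\cY$, let $\cU\subset\cY$ be open in the classical topology, and let $s$ be a continuous section of $F$ over $\cU$ with compact zero set. We first define a class
\[
\langle\cU,F,s\rangle\in MU_*(|\cU|).
\]

Choose a finite-dimensional vector space $\Gamma$ with a linear map to the algebraic sections of $F$ on $\cY$, whose image generates them over $\C[Y]^H$. Orbits are closed and $H_\C$ is reductive, so $\Gamma$ surjects onto the stabilizer invariants in each fiber of $F$. Let $Z_\Gamma\subset|\cY|\times\Gamma$ be the reduced Zariski closure of
\[
\{(y,\sigma): y\text{ is free and }\sigma(y)=0\}.
\]
The latter set is a vector bundle over the free locus, so $Z_\Gamma$ is a variety, possibly empty. All its points satisfy $\sigma(y)=0$.

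A continuous map $c:|\cU|\to\Gamma$ defines a section $s_c(y)=c(y)(y)$. Call $c$ \emph{admissible} if $s_c$ is homotopic to $s$ with compact total zero set. Admissible maps exist. Indeed, near a point with $s\ne0$, some $\sigma\in\Gamma$ satisfies $|\sigma-s|<|s|$, and a partition of unity gives $|s_c-s|<|s|$ outside a compact set. For admissible $c$, the map
\[
\tilde Z_\Gamma|_{|\cU|}\to\Gamma,\qquad (y,\sigma)\mapsto\sigma-c(y),
\]
is defined on a complex manifold and has compact zero set. We let $\langle\cU,F,s\rangle$ be the image in $MU_*(|\cU|)$ of its localized Euler class. The same partition of unity argument on $\cU\times[0,1]$, relative to the ends, shows that the class is independent of $c$ and invariant under homotopies of $s$. It is then also invariant under shrinking.

\begin{lem}\label{l:alg}
The class is independent of $\Gamma$. Moreover, let $p:\cY'\to\cY$ be an affine morphism of models, $\tau$ an algebraic section of an algebraic bundle $V$ on $\cY'$, and $\cU'\subset p^{-1}(\cU)$ an open set. Suppose that $\tau$ is transverse to zero on $\cU'$ and that $p:\cU'\cap\tau^{-1}(0)\to\cU$ is an isomorphism. Then
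\[
p_*\langle\cU',F\oplus V,s\oplus\tau\rangle=\langle\cU,F,s\rangle.
\]
\end{lem}

\begin{proof}
Compute the right side with $(\Gamma,c)$. Let $\Gamma'$ be a generating space for $F\oplus V$ which contains $\tau=(0,\tau)$, and write its elements as $\sigma'=(\sigma'_F,\sigma'_V)$. Compute the left side with $\Gamma\oplus\Gamma'$ and the admissible map $(c,\tau)$.

Let $\cW\subset\cY'\times\Gamma'$ be defined by $\sigma'_V(y')=0$. At its points $(y',\tau)$ with $y'\in\cU'$, the map $\cW\to\cY\times\Gamma'$ is \'etale and preserves stabilizers. Luna's fundamental lemma \cite{Lun} says that, on a Zariski neighborhood of such a point, this map is the base change of an \'etale map of coarse spaces. So $\Gamma$ generates the sections of $F$ there, and $\sigma'_F=s_\phi$ for a regular map $\phi$ from a Zariski open set of $|\cW|$ to $\Gamma$. Hence
\[
(y',\sigma,\sigma')\mapsto\big(p(y'),\,\sigma+\phi(y',\sigma'),\,\sigma'\big)
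\]
is an \'etale map from an open part of $Z_{\Gamma\oplus\Gamma'}$ to $Z_\Gamma\times\Gamma'$. By Lemma \ref{l:res}, the map $\tilde Z_{\Gamma\oplus\Gamma'}\to\Gamma'$ is smooth there, and its fiber over $\tau$ is the resolution of the fiber of $Z_{\Gamma\oplus\Gamma'}$. That fiber is the base change of $Z_\Gamma$ to $|\tau^{-1}(0)|$, which is \'etale over $|\cY|$ at these points. So over $|\cU'|$ the equation $\sigma'=\tau$ cuts out $\tilde Z_\Gamma|_{|\cU|}$ transversally. The remaining equation is $\sigma=c$. This proves the formula for these choices.

The case $p=\id$, $V=0$ shows that $\Gamma$ and $\Gamma\oplus\Gamma'$ give the same class. By symmetry, so does $\Gamma'$.
\end{proof}

\begin{lem}\label{l:section}
Let $p:\cY'\to\cY$ be a smooth affine morphism of models with relative tangent bundle $T_p$, and let $j$ be a $C^\infty$ section of $p$ over $\cU$. Let $\epsilon$ be a $C^\infty$ section of $T_p$ on a neighborhood $\cU'\subset p^{-1}(\cU)$ of $j(\cU)$, which vanishes exactly on $j(\cU)$ and has vertical derivative the identity there. Then $p_*\langle\cU',F\oplus T_p,s\oplus\epsilon\rangle=\langle\cU,F,s\rangle$.
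\end{lem}

\begin{proof}
Embed $\cY'$ as a closed substack of an algebraic vector bundle $V\to\cY$. Exact sequences of bundles on a model split, so $V|_{\cY'}=T_p\oplus\nu$ algebraically. By Lemma \ref{l:alg} we may pass to the total space of $\nu$, with the section $s\oplus(\epsilon+n)$ of $F\oplus V$, where $n$ is tautological.

The map $\nu\to V$, $(y',n)\mapsto y'+n$, is an open embedding near $j(\cU)$. Let $v$ be the tautological section on $V$. Then $\epsilon+n$ and $v-j$ vanish on $j(\cU)$ and have the same vertical derivative there. After shrinking, the linear homotopy between them has no other zeros. So Lemma \ref{l:alg}, with the zero bundle, identifies our class with $\langle V|_{\cU},F\oplus V,s\oplus(v-j)\rangle$. Scale $j$ to zero and apply Lemma \ref{l:alg} with $\tau=v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:MU}]
We shrink charts freely, and embeddings are required to induce isomorphisms on stabilizers. If $\cU\to[Y/H_\C]$ is representable, then near a compact set every complex vector bundle on $\cU$ is a summand of one associated with a representation of $H$ \cite{Seg}.

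A \emph{presentation} of $(\cU,\cE,s)$ consists of a smooth embedding $f:\cU\to\cY$ in a model, with normal bundle $\nu_f$, an algebraic bundle $F$ on $\cY$, and a real isomorphism $\psi:\cE\oplus\nu_f\cong f^*F$. We require the resulting identification $T\cU-\cE=f^*(T\cY-F)$ to respect the stable complex structures. A tubular neighborhood identifies the stabilization by $\nu_f$ with a triple of the kind treated above, and we define $[\KK]$ to be the image of its class. Different tubular neighborhoods give homotopic triples.

Suppose that $p:\cY'\to\cY$ is smooth and affine and that $f'$ lifts $f$. Then $\nu_{f'}=\nu_f\oplus T_p$, and $(f',F\oplus T_p)$ is again a presentation, which we call a \emph{refinement}. The lift extends to a section of $p$ over the tubular neighborhood. So by Lemma \ref{l:section}, refinement does not change the class.

\emph{Step 1: Presentations exist.} Write $\cU=[U/H]$ and embed $U$ equivariantly in an orthogonal representation $W$. Let $\delta(w)$ be the Gram determinant of the vectors $\xi_iw$, where $(\xi_i)$ is a basis of $\fh$ which is orthonormal for an invariant inner product. This is an invariant polynomial, and $Y=\{\delta\neq0\}\subset W_\C$ has finite stabilizers. By the polar decomposition, an element of $H_\C$ which takes one real point of $Y$ to another lies in $H$. So $\cU\to[Y/H_\C]$ is an embedding $f$.

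After multiplying $Y$ by a representation, the stable complex structure gives a complex structure on $\cE\oplus\nu_f$. This bundle is a summand of a representation $V$. So $f$ lifts to the product of $Y$ with the smooth affine variety of idempotents in $\operatorname{End}V$. We take for $F$ the sum of the tautological image bundle and the tangent bundle of that variety.

\emph{Step 2: Two presentations have refinements with the same $(\cY,f)$.} Let the models be $[Y_i/H_{i,\C}]$ for $i=1,2$, and choose faithful representations $V_i$ of $H_i$. On $\cU$, the bundle associated with $V_2$ is a summand of the bundle associated with some representation $V_1'$ of $H_1$. This gives a section of the bundle with fiber
\[
Y_{12}=\{(a,b)\in\operatorname{Hom}(V_2,V_1')\times\operatorname{Hom}(V_1',V_2):ba=\id\}.
\]
The variety $Y_{12}$ is smooth and affine, and $H_{2,\C}$ acts freely on it. Define $Y_{21}$ symmetrically. The model $[Y_1\times Y_2\times Y_{12}\times Y_{21}/(H_1\times H_2)_\C]$ is smooth and affine over both given models, and it receives a common lift.

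\emph{Step 3: The class is well defined.} We now have $(F_1,\psi_1)$ and $(F_2,\psi_2)$ for the same $f$. They induce the same stable complex structure. So, after refining by a representation, $\psi_2\psi_1^{-1}$ is homotopic to a complex linear isomorphism. By homotopy invariance we may assume that it is complex linear. It then lifts $f$ to $\operatorname{Isom}(F_1,F_2)$, which is smooth and affine over $\cY$. The two resulting refinements are algebraically isomorphic.

\emph{Step 4: The axioms.} A presentation of a stabilization restricts along the zero section to a presentation of the original chart, with the same triple. The rest of (V1) is clear. For (V2), use the product presentation, the generating space $\Gamma_1\oplus\Gamma_2$ and the map $(c_1,c_2)$. Then $Z_{\Gamma_1\oplus\Gamma_2}=Z_{\Gamma_1}\times Z_{\Gamma_2}$, and Lemma \ref{l:res} applies. Over the free locus, $\tilde Z_\Gamma$ is the kernel of $\Gamma\to F$. Solving the component of $\sigma=c$ in this kernel leaves the equation $s_c=0$, which gives (V3). For (V4), use $\Gamma\oplus\C^m$ and the map $(c,\phi)$, and note that $Z_{\Gamma\oplus\C^m}=Z_\Gamma\times\{0\}$.
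\end{proof}

\section{Shift operators}\label{s:shift}

From now on we fix a virtual class with values in $E$.

\subsection{Overview of the construction}

Let $B$ be a $U$-manifold with a Hermitian line bundle $\ell$. For a space $Y$ with a circle action put $Y_B=S(\ell)\times_{S^1}Y$. The circle rotates $\PP^1$, so that the vertical tangent bundle of $\PP^1_B$ along $0$ is $\ell$. We put $u=c_1(\ell)$.

\begin{defn}
A \emph{family} over $(B,\ell)$ is a principal $G$-bundle $\cP$ on $\PP^1_B$. We write $P=\cP\times_GM$, and $P_0,P_\infty\to B$ for its restrictions to the two poles. A family is \emph{constant} if it is pulled back from $B$. Given an isomorphism $\cP|_\infty\cong\cP'|_0$, we define $\cP'\#\cP$ as the pull-back of $\cP\cup\cP'$ under the map $\PP^1\to\PP^1\vee\PP^1$ which collapses the equator.
\end{defn}

Principal bundles and their isomorphisms can be smoothed, also equivariantly, and we do so without comment. Choose a smooth family of almost complex structures $J_b$ on the fibers $P_b$ of $P\to B$, such that $P_b\to\PP^1_b$ is holomorphic and its fibers are $\omega$-tame. These choices form a contractible space.

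Let $\Mbar_A(\cP)$ be the space of pairs $(b,v)$, where $v:(C,x_0,x_\infty)\to P_b$ is a $J_b$-holomorphic stable map of genus zero. We require that $v$ has degree one over $\PP^1_b$, that $x_0,x_\infty$ lie over $0,\infty$, and that $v$ represents $A$ under $P\to EG\times_GM$. Evaluation gives a map
\[
\ev:\Mbar_A(\cP)\to P_0\times_BP_\infty.
\]
The coupling form of a connection, plus a large multiple of a closed fiberwise area form on $\PP^1_B$, tames all $J_b$. Its integral over $v$ is $\omega_G(A)$ plus a constant. By Gromov compactness, the union of the $\Mbar_A(\cP)$ with $\omega_G(A)\le c$ is compact. We will equip these spaces with charts, regard their classes as correspondences, and apply the result to the family of Seidel spaces over a cycle in $LG/K$.

\subsection{Charts for the moduli spaces}\label{ss:charts}

We use the global Kuranishi charts of \cite[\S6]{AMS21}, in the form developed in \cite{AMS23,HS}. We recall the three choices involved, since we will have to pull them back.

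\emph{Framing.} Choose $\eta\in H^2(P;\Z)$ which is non-negative on all $J_b$-holomorphic spheres, and positive on the non-constant ones contained in a copy of $M$. A multiple of a rational class close to the taming class will do. Give each component of $C$ its $\eta$-degree as a \emph{weight}. The total weight $d$ is locally constant on $\Mbar_A(\cP)$, and we treat each value separately.

Let $\fG_d$ be the smooth stack of prestable genus zero curves $(C,x_0,x_\infty)$, with a degree one map to $(\PP^1,0,\infty)$ and non-negative integer weights of sum $d$, such that contracted components of weight zero have at least three special points. Such a curve has a unique line bundle whose degrees are the weights. It is globally generated and has $d+1$ independent sections. Hence $\fG_d=[\cF/H_\C]$, where $H=PU(d+1)$ and $\cF$ is the smooth variety of the resulting stable maps to $\PP^1\times\PP^d$. Rotation acts on $\cF$ and commutes with $H_\C$. Let $\widetilde{\mathcal M}$ be the space of stable maps together with a lift of the domain to $\cF_B$. The group $H_\C$ acts properly on it, with quotient the moduli space.

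\emph{Slice.} By properness there is an $H_\C$-equivariant map $h:\widetilde{\mathcal M}\to H_\C/H\cong\fh$, unique up to equivariant homotopy. The set $h^{-1}(0)$ is compact, and its quotient by $H$ is the moduli space.

\emph{Perturbation.} Choose a unitary $H$-representation $W$ and an equivariant linear map $\lambda$ from $W$ to inhomogeneous terms. These are $(0,1)$-forms on the fibers of the universal curve over $\cF_B$, depending smoothly on a point of $P$, with values tangent to $M$, and vanishing near the nodes and marked points. We require $D_v+\lambda$ to be onto along $h^{-1}(0)$, where $D_v$ is the linearized operator in the directions tangent to $M$. This can be arranged by compactness and the Peter--Weyl theorem.

The \emph{thickening} $\cT$ is a small invariant neighborhood of $h^{-1}(0)$ in the space of triples $(\varphi,v,w)$ with
\[
\bar\partial v+\lambda(w)=0.
\]
Here $\varphi\in\cF_B$, $w\in W$, and $v$ lifts the map $C_\varphi\to\PP^1_B$ to $P$, with $\eta$-degrees equal to the weights. We extend $h$ to an $H$-equivariant map on $\cT$. Besides Gromov compactness, our only analytic input is the following standard gluing theorem.

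\begin{thm}[{\cite{Swa}, \cite[\S6]{AMS21}, \cite{HS}}]\label{t:analytic}
The map $\cT\to\cF_B$ has local product charts whose transition maps are fibrewise smooth, that is, have continuous fiberwise derivatives of all orders. Its vertical tangent bundle is $\ker(D_v+\lambda)$. The $H$-action, the map $w$, and evaluation at smooth points of the curve are fibrewise smooth. If $W$ is large enough, the kernels remain a vector bundle while $D_v$ is deformed linearly to its complex linear part.
\end{thm}

The references treat maps to a fixed almost complex manifold. To apply them, take as target the part of $P$ over a complex coordinate ball in $B$. The projections of our curves to the product of the ball and $\PP^1$ are unobstructed, so prescribing them is a transverse condition. Note also that $w$ and finitely many evaluation maps provide local fiber coordinates. They therefore determine the fibrewise smooth structure, which in particular commutes with base change.

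We turn $\cT$ into a chart as follows. After shrinking, embed it fibrewise in $\cF_B\times V$ for a unitary representation $V$. An equivariant embedding is obtained from any embedding by approximating its coordinates with $H$-finite functions. Let $\nu$ be the fibrewise normal bundle. The fibrewise tubular neighborhood $O$ is open in the smooth manifold $\cF_B\times V$, and we put
\[
\KK=\big([O/H],\ W\oplus\fh\oplus\nu,\ w\oplus h\oplus\mathrm{taut}\big).
\]
Its virtual tangent bundle is $T\cF_B-\fh_\C+\ker(D_v+\lambda)-W$. By Theorem \ref{t:analytic} this is stably complex, and its rank is $\dim B+\dim M+2c_1^G(A)$.

The construction applies without change to the other stacks of weighted genus zero curves that occur in Section \ref{s:prop}, and so does the next lemma.

\begin{lem}\label{l:choices}
For any map $\theta$ from the moduli space to a manifold, $\theta_*[\KK]$ is independent of the embedding, perturbation, slice and framing. Moreover, an equation on $\cT$ which is fibrewise smooth and fibrewise transverse may be solved without changing the class.
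\end{lem}

\begin{proof}
Two embeddings $\iota_1,\iota_2$ are joined, after stabilization, by the family $(\cos t\,\iota_1,\sin t\,\iota_2)$. So they give the same class.

Let $\cT'\subset\cT$ be the zero set of a fibrewise transverse equation, and restrict the embedding to it. After shrinking, the two charts have the same $O$ and isomorphic bundles. The components of the two sections which cut out $\cT'\subset O$ have the same fibrewise derivative along $\cT'$, and the other components agree on $\cT'$. So near $\cT'$ the linear homotopy between the sections has constant zero set. This proves the last statement.

Two perturbations are compared with their direct sum, in whose thickening the equations $w_1=0$ and $w_2=0$ are each fibrewise transverse. Two slices are homotopic, and we can choose $\lambda$ to work along the whole homotopy.

Finally, given two framings, form the fiber product $\cF_{12}$ of $\cF_1$ and $\cF_2$ over the stack of curves without weights. It carries an action of $(H_1\times H_2)_\C$ and can be used as a framing, with both systems of weights. Forgetting weights is \'etale, and both systems are determined by $v$. So pulling back a perturbation from $\cF_1$ gives a thickening which is a principal $H_{2,\C}$-bundle over $\cT_1$. Its quotient by $H_2$ is a vector bundle with fiber $\fh_2$, and we take the tautological section as the second component of the slice. The chart is then a stabilization of the first chart. The complex structures agree, because $T\cF_{12}-\fh_{2,\C}=T\cF_1$. The same holds for $\cF_2$, and the two charts over $\cF_{12}$ differ only in choices already treated.
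\end{proof}

We write $[\Mbar_A(\cP)]$ for the resulting class.

\subsection{Main construction}\label{ss:main}

Let $\kappa_A\in E^*(P_0\times_BP_\infty)$ be Poincar\'e dual to $\ev_*[\Mbar_A(\cP)]$. Define a $\Lambda$-linear map of degree zero by
\[
\cC_{\cP}:QE^*(P_0)\to QE^*(P_\infty),\qquad \cC_{\cP}(x)=\sum_Aq^A\,\pr_{\infty!}(\kappa_A\cdot\pr_0^*x).
\]

\begin{lem}\label{l:natural}
The classes $\kappa_A$ are independent of $J$, and they commute with pull-back along maps $\rho:B'\to B$ of $U$-manifolds. Consequently $\cC_{\cP}$ is $E^*(B)$-linear and commutes with $\rho^*$ and $\rho_!$.
\end{lem}

\begin{proof}
Let $\rho$ be smooth, and pull back $J$ and all other choices. The chart over $B'$ is then the fiber product of $\KK$ with $B'$ along the submersion $O\to B$. We may replace $\ev$ by a smooth approximation over $B$. So the claim about $\rho$ follows from \eqref{eq:gysin}. Two choices of $J$ are the restrictions of one choice over $B\times S^2$ along two homotopic inclusions, so they give the same classes. Continuous maps $\rho$ are homotopic to smooth ones. The last sentence follows from base change and the projection formula.
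\end{proof}

We denote $\cC_{\cP}$ by $\sg$ when $\cP$ is constant. In that case we can take each $J_b$ to be a product. The curves with $\omega_G(A)=0$ are the constant sections. They are regular and have no automorphisms, so by (V3) they contribute the identity. All other curves have energy bounded below by a positive constant. Hence $\sg$ is invertible, with
\begin{equation}\label{eq:ginv}
\sg^{-1}=\sum_{k\ge0}(-1)^k(\sg-\id)^k.
\end{equation}

\begin{defn}
The \emph{shift operator} of $\cP$ is $S_{\cP}=\sg^{-1}\circ\cC_{\cP}$, where $\sg$ belongs to the constant family defined by $\cP|_\infty$.
\end{defn}

It inherits the linearity and naturality in Lemma \ref{l:natural}, and it is the identity for constant families.

Let $D_0,D_\infty\subset\PP^1$ be the two hemispheres. There is a $G$-bundle on $LG/K\times\PP^1$, obtained by gluing $(LG\times_KG)\times D_0$ to $(LG/K\times G)\times D_\infty$ by
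\[
([\gamma,\xi],z)\sim([\gamma],\gamma(z)\xi,z),\qquad |z|=1.
\]
It is $\hat K$-equivariant: $(\zeta,k)$ sends $\gamma$ to $k\gamma(\zeta^{-1}\,\cdot\,)$ and $z$ to $\zeta z$, and on the second piece it also multiplies the $G$-coordinate by $k$. For $K=T$, its associated $M$-bundle is the universal Seidel space of \cite[\S3.1]{GMP}.

Let $\alpha=(N,f,a)$ be a cycle and $(X,Q)$ a test pair. Pulling back by $f$ and twisting by $Q$ gives a family $\cP_{f,Q}$ over $B=N_Q$, with $\ell$ associated to $Q$ by $\hat K\to S^1$. It has $P_0=M_{Q^f}$ and $P_\infty=(N\times M)_Q$. Let $\pi:(N\times M)_Q\to M_Q$ be the projection. We define
\begin{equation}\label{eq:action}
\cS(\alpha,x)_Q=\pi_!\big(a_Q\cdot S_{\cP_{f,Q}}(x_{Q^f})\big).
\end{equation}

\begin{lem}
Formula \eqref{eq:action} defines an element of $QE^*_{\hat K}(M)$, which depends only on $x$ and on the class of $\alpha$.
\end{lem}

\begin{proof}
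Lemma \ref{l:natural} and base change give compatibility with pull-back of test pairs. Lemma \ref{l:natural} and the projection formula show that $(N,f,a)$ and $(N',f',\rho_!a)$ give the same result.

It remains to check that the Novikov condition holds uniformly in $(X,Q)$. Choose a $\hat K$-invariant connection on the $G$-bundle over $N\times\PP^1$ and a $G$-invariant tame almost complex structure on $M$. They induce a choice of $J$ for every test pair, and each $(P_b,J_b)$ is isomorphic to a member of one compact family, indexed by $N$. So the classes $A$ which contribute to $\cC_{\cP_{f,Q}}$ lie in a fixed set with finitely many elements below each energy. The same holds for $\sg^{-1}$, whose exponents are sums of classes of holomorphic spheres in $M$.
\end{proof}

\section{Properties of shift operators}\label{s:prop}

\subsection{The gluing formula}

When the sphere degenerates, the moduli space degenerates to a normal crossing divisor. We first prove an identity in the universal local model of such a degeneration. Since moduli spaces have isotropy, we need it in tom Dieck's homotopical equivariant cobordism $MU^*_\TT$ \cite{tD}, and not only in the Borel theory.

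Fix $d\ge0$. Let $t=t_0\cdots t_d$ on $\C^{d+1}$, and let $\TT\subset(S^1)^{d+1}$ be the subtorus which preserves $t$. Let $\chi_j$ be the character by which $\TT$ scales $t_0\cdots t_{j-1}$. Thus $\chi_0=\chi_{d+1}=1$, the characters $\chi_1,\dots,\chi_d$ form a basis, and $t_j$ is scaled by $\chi_{j+1}/\chi_j$. For $0\le a<b\le d$, let
\[
C_{ab}\subset(\PP^1)^{b-a}\times\C^{b-a-1}
\]
be the smooth variety with coordinates $r_{a+1},\dots,r_b$ and $t_{a+1},\dots,t_{b-1}$, defined by the homogenized equations $r_{j+1}=t_jr_j$. It is a family of chains of spheres over $\C^{b-a-1}$. The torus acts on it, scaling $r_j$ by $\chi_j$. For a sequence $\bj=(j_0<\dots<j_k)$ in $\{0,\dots,d\}$, with $k\ge0$, put
\[
R_{\bj}=\C^{j_0}\times C_{j_0j_1}\times\dots\times C_{j_{k-1}j_k}\times\C^{d-j_k}.
\]
This is a smooth variety of dimension $d$, proper over the subspace $\{t_{j_0}=\dots=t_{j_k}=0\}$. Let $R=\{t=\frac12\}$.

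\begin{lem}\label{l:universal}
In $MU^2_\TT(\C^{d+1},\{|t|\ge1\})$, the Gysin classes satisfy
\[
[R]=\sum_{k\ge0}(-1)^k\sum_{j_0<\dots<j_k}[R_{\bj}].
\]
\end{lem}

\begin{proof}
This is clear for $d=0$, so let $d\geq 1$. Call the right side $\xi$.

\emph{Step 1: $\xi$ maps to zero in $MU^2_\TT(\C^{d+1})=MU^2_\TT(pt)$.} The Euler classes $e(\chi)$ of non-trivial characters are not zero divisors in $MU_\TT^*(pt)$ \cite{Sin,Hau}. So we may invert them and use the fixed point formula \cite{tD}. Put
\[
\delta_m=e(\chi_{m+1}/\chi_m),\qquad \alpha_m=e(\chi_m^{-1})^{-1}\ \ (m\ge1),\qquad\beta_m=e(\chi_{m+1})^{-1}\ \ (m<d).
\]
Then $\delta_0\beta_0=1$ and $\alpha_d\delta_d=1$.

The fixed points of $C_{ab}$ lie over the origin and are indexed by $a\le m\le b$. At the $m$th one, $r_j=\infty$ for $j\le m$ and $r_j=0$ for $j>m$. For $m=a$, local coordinates are $r_{a+1}$ and the $t_j$. For $m=b$, they are $1/r_b$ and the $t_j$. For the other $m$, they are $1/r_m$, $r_{m+1}$ and the $t_j$ with $j\ne m$. So the Gysin class of $C_{ab}\to\C^{b-a-1}$ is
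\[
c_{ab}=\beta_a+\sum_{a<m<b}\alpha_m\delta_m\beta_m+\alpha_b,
\]
and $[R_{\bj}]$ maps to $\delta_{j_0}c_{j_0j_1}\delta_{j_1}\cdots c_{j_{k-1}j_k}\delta_{j_k}$.

Let $f_b$ be the signed sum of these products over all $\bj$ with last entry $b$. For $1\le b\le d$ put $\bar f_b=\sum_{a<b}f_a$ and $\gamma_b=\sum_{a<b}f_a(c_{ab}-\alpha_b)$. Then $f_0=\delta_0$, and
\[
f_b=\delta_b\Big(1-\sum_{a<b}f_ac_{ab}\Big)=\delta_b(1-\gamma_b-\alpha_b\bar f_b).
\]
We claim that $\gamma_b=1$. Indeed, $\gamma_1=\delta_0\beta_0=1$. If $\gamma_b=1$ and $b<d$, then $f_b=-\alpha_b\delta_b\bar f_b$, and therefore
\[
\gamma_{b+1}-\gamma_b=\bar f_b\,\alpha_b\delta_b\beta_b+f_b\beta_b=0.
\]
So the image of $\xi$ is $\bar f_d+f_d=(1-\alpha_d\delta_d)\bar f_d=0$.

\emph{Step 2.} The torus acts freely on $\{|t|\ge1\}$, and $t/|t|$ is a homotopy equivalence from the quotient to $S^1$. Hence $MU^1_\TT(\{|t|\ge1\})=MU^1(S^1)=\Z$, and the coboundary of a generator is $[R]$. By Step 1 and the exact sequence of the pair, $\xi=m[R]$ for an integer $m$. Now forget the action and restrict to the line $t_1=\dots=t_d=1$. Among the $R_{\bj}$, only $R_{(0)}=\{t_0=0\}$ meets this line. It does so transversally in one point, and so does $R$. Therefore $m=1$.
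\end{proof}

\begin{thm}\label{t:glue}
For composable families, $\cC_{\cP'\#\cP}=\cC_{\cP'}\circ\sg^{-1}\circ\cC_{\cP}$. Hence $S_{\cP'\#\cP}=S_{\cP'}\circ S_{\cP}$.
\end{thm}

\begin{proof}
\emph{Step 1: The degeneration.} Let $\Sigma\subset\PP^1\times\PP^1\times\C$ be the smooth surface $z'=tz$. The circle rotates $z$ and $z'$. The fiber $\Sigma_0=\{z'=0\}\cup\{z=\infty\}$ is $\PP^1\vee\PP^1$, and there are two sections, $(0,0)$ and $(\infty,\infty)$. Choose an equivariant retraction $\Sigma\to\Sigma_0$ which is constant on both sections and collapses the circle $|zz'|=1$ in each smooth fiber. Pulling back $\cP\cup\cP'$ gives a bundle on $\Sigma_B$ which restricts to $\cP'\#\cP$ at $t=\frac12$. Choose $J$ and $\eta$ as before on the associated $M$-bundle over $|t|\le2$.

Let $\Mbar_A$ be the compact space of two-pointed stable maps of class $A$ which project with bidegree $(1,1)$ onto some $\Sigma_t$ with $|t|\le2$, with the marked points over the two sections. It has an evaluation map to $P_0\times_BP'_\infty$. Fix the total weight $d$. Let $\fN_d=[\cF/H_\C]$ be the corresponding stack of weighted curves, defined like $\fG_d$. The construction of \S\ref{ss:charts} gives a chart $\KK$ over $|t|<2$. Its zero set is not compact, but it is proper over this disc.

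\emph{Step 2: The map to the local model.} Call the chain of components which joins $x_0$ to $x_\infty$ the \emph{spine}. Locally in a family of two-pointed curves, a degree one function with values $0,\infty$ at $x_0,x_\infty$ is determined up to a unit by the component of the spine on which it is non-constant. The functions for two adjacent components differ by the smoothing parameter of the node between them. It follows that $\fN_d$ is smooth over the stack of prestable curves. It also follows that $t=z'/z$ is, up to a unit, the product of the smoothing parameters of the nodes between the components carrying $z$ and $z'$.

Label each such node by the total weight on the side of $x_0$. By stability, different nodes have different labels. Let $\mathfrak D_j\subset\fN_d$ be the locus where there is a node with label $j$. These are smooth divisors with normal crossings, and $\operatorname{div}(t)=\sum_{j=0}^d\mathfrak D_j$. Their defining sections $t_j$ give a smooth, rotation invariant map
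\[
\fN_d\to[\C^{d+1}/\TT_\C].
\]
Choose invariant metrics on the bundles $\mathcal O(\mathfrak D_j)$ over $\cF$. We obtain a principal $\TT$-bundle on $\KK$ with an equivariant map to $\C^{d+1}$. This map is transverse to $R$ and to all $R_{\bj}$, because these are $\TT_\C$-varieties over $\C^{d+1}$.

A class in $MU^2_\TT(\C^{d+1},\{|t|\ge1\})$ is represented by an equivariant map from $S^V\wedge(\C^{d+1}/\{|t|\ge1\})$ to the Thom space of a complex vector bundle $\mu$, for some unitary representation $V$. On the $V$-bundle over $\KK$, take the open preimage of the total space of $\mu$, and add the equation that the image lies in the zero section. The result is a chart with compact zero set. Suspending the representative stabilizes this chart, a homotopy gives a family of charts, and a sum gives a disjoint union. By (V1), the class of the chart therefore depends only on the cobordism class, and does so additively. The Pontryagin--Thom representative of $[R_{\bj}]$ gives a stabilization of the transverse fiber product $\KK_{\bj}$ of $\KK$ with $R_{\bj}$. In the same way $[R]$ gives the fiber of $\KK$ at $t=\frac12$. So Lemma \ref{l:universal} yields, in total weight $d$,
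\begin{equation}\label{eq:cobordism}
\theta_*[\Mbar_A(\cP'\#\cP)]=\sum_{k\ge0}(-1)^k\sum_{j_0<\dots<j_k}\theta_*[\KK_{\bj}]
\end{equation}
for every map $\theta$ from $\Mbar_A$ to a manifold.

\emph{Step 3: The domains of $\KK_{\bj}$.} We claim that there is a rotation equivariant isomorphism
\begin{equation}\label{eq:domains}
\fN_d\times_{[\C^{d+1}/\TT_\C]}[R_{\bj}/\TT_\C]\;\cong\;\fG_{j_0}\times\fG_{j_1-j_0}\times\dots\times\fG_{j_k-j_{k-1}}\times\fG_{d-j_k}.
\end{equation}
Cut a curve in $\mathfrak D_{j_0}\cap\dots\cap\mathfrak D_{j_k}$ at the nodes with these labels. The first and last pieces carry $z$ and $z'$, and give the two outer factors. A middle piece, between consecutive labels $a<b$ of $\bj$, is an arbitrary stable two-pointed weighted curve of weight $b-a$.

On the universal curve over $\fN_d$, the expression $p_j=t_0\cdots t_{j-1}z$ defines a degree one map to $\PP(\chi_j\oplus1)$. It is non-constant on the component of the spine that one reaches from the component of $z$ by crossing all nodes with label less than $j$. Since $p_{j+1}=t_jp_j$, the map $(p_{a+1},\dots,p_b)$ identifies the family of spines of the middle piece with the pull-back of $C_{ab}$. So the factor $C_{ab}$ of $R_{\bj}$ chooses a point $r$ on this spine.

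Such a point is the same as a degree one map $z''$ to $(\PP^1,0,\infty)$, namely the one with $z''(r)=1$. If $r$ is a node or an end of the spine, one first inserts a component of weight zero there. In families this is the usual stabilization at a new marked point. Its inverse forgets $z''$, contracts the component carrying it if that becomes unstable, and records the image of the point $z''=1$. This proves \eqref{eq:domains}. Rotation multiplies $z''$ and all $p_j$ by the same scalar, so it fixes $r_j=p_j/z''$. The isomorphism is therefore equivariant.

\emph{Step 4: The class of $\KK_{\bj}$.} Over the right side of \eqref{eq:domains}, glue the $k+2$ curves end to end and map them to $\Sigma_0$, contracting the middle ones to the node. The space of holomorphic lifts of these maps is the part with the prescribed weights of
\begin{equation}\label{eq:chain}
\bigsqcup_{\substack{A_0+\dots+A_{k+1}=A\\ A_1,\dots,A_k\ne0}}
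\Mbar_{A_0}(\cP)\times_{P_\infty}\Mbar_{A_1}(\cP^c)\times_{P_\infty}\dots\times_{P_\infty}\Mbar_{A_k}(\cP^c)\times_{P_\infty}\Mbar_{A_{k+1}}(\cP').
\end{equation}
Here $\cP^c$ is the constant family of $\cP|_\infty$, with the product almost complex structure and with $\eta$ pulled back from $P_\infty$. For this family, positive weight is equivalent to $A_i\ne0$.

We have two thickenings of this space. The first is the pull-back of the thickening over $\fN_d$, which defines $\KK_{\bj}$. The glued curves differ from the pulled back ones only by the inserted components. The pulled back perturbation vanishes on these, so a solution restricts there to a holomorphic sphere in $M$ of weight zero, which is constant. The inserted components thus change neither the solutions nor the kernels and cokernels of the linearized operators. So this is a thickening for the glued curves.

For the second, choose thickenings of the $k+2$ factors for which evaluation at the two marked points is a fibrewise submersion. Take their product over $B$ and solve the matching conditions. By the last statement of Lemma \ref{l:choices}, its class is that of the fiber product of the charts of the factors. The complex structures agree, because throughout the deformation of $D_v$ the kernel on the glued curve is cut out from the sum of the kernels by the same matching conditions.

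By Lemma \ref{l:choices} the two thickenings give the same class. By (V2) and \eqref{eq:gysin}, the fiber product of charts defines the composition of the corresponding operators. Now take $\theta=\ev$ in \eqref{eq:cobordism} and sum over $A$ and $d$. We obtain
\[
\cC_{\cP'\#\cP}=\sum_{k\ge0}(-1)^k\,\cC_{\cP'}\circ(\sg-\id)^k\circ\cC_{\cP},
\]
and \eqref{eq:ginv} finishes the proof.
\end{proof}

\subsection{Main properties}

\subsubsection{Module property}

\begin{thm}\label{t:module}
Formula \eqref{eq:action} makes $QE^*_{\hat K}(M)$ a unital module over $\hat E_*^{\hat K}(LG/K)$. It is $E^*_{\hat K}(pt)$-linear in $\alpha$ and $\Lambda$-linear in $x$.
\end{thm}

\begin{proof}
The linearity and the grading are clear from the formula. The base point gives constant families, so it acts as the identity.

Let $\alpha_i=(N_i,f_i,a_i)$ for $i=1,2$, and let $(X,Q)$ be a test pair. Put
\[
B_1=(N_1)_Q,\qquad Q_1=Q^{f_1},\qquad B_2=(N_2)_{Q_1},\qquad Q_2=Q_1^{f_2}.
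\]
We denote the projections $B_2\to B_1\to X$, and the induced maps of $M$-bundles, by $\pi_2$ and $\pi_1$. There are families $\cP_1=\cP_{f_1,Q}$ over $B_1$ and $\cP_2=\cP_{f_2,Q_1}$ over $B_2$. By \eqref{eq:conv}, the family of $\alpha_1*\alpha_2$ also has base $B_2$. Its clutching function is the product of the two clutching functions, so it is $\pi_2^*\cP_1\#\cP_2$. Theorem \ref{t:glue} and Lemma \ref{l:natural} give
\begin{align*}
\cS(\alpha_1*\alpha_2,x)_Q
&=\pi_{1!}\pi_{2!}\big(a_1a_2\cdot S_{\pi_2^*\cP_1}S_{\cP_2}(x_{Q_2})\big)\\
&=\pi_{1!}\Big(a_1\cdot S_{\cP_1}\,\pi_{2!}\big(a_2\cdot S_{\cP_2}(x_{Q_2})\big)\Big)\\
&=\pi_{1!}\big(a_1\cdot S_{\cP_1}(\cS(\alpha_2,x)_{Q_1})\big)=\cS(\alpha_1,\cS(\alpha_2,x))_Q.\qedhere
\end{align*}
\end{proof}

\subsubsection{Quantum connection}\label{ss:connection}

An equivariant line bundle $L$ on $M$ induces a line bundle on $P$, also denoted by $L$. A connection on it makes $v^*L$ holomorphic on each curve. Call a subcurve a \emph{branch} if it is cut off by one node and is contracted in $\PP^1$. Locally on the stack of curves, each branch $\Theta$ sweeps out a Cartier divisor in the universal curve, lying over the locus where its node persists. The bundle $\mathcal O(\Theta)$ has degree $-1$ on the component of $\Theta$ at the node, degree $1$ on the other component at the node, and degree zero elsewhere. Let $m_\Theta$ be the degree of $v^*L$ on $\Theta$. Then
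\[
\tilde L=v^*L\otimes\mathcal O\Big(\sum_\Theta m_\Theta\Theta\Big)
\]
is a globally defined line bundle on the universal curve over $\Mbar_A(\cP)$, and it has degree zero on every component of every branch. Put $\cL_0=x_0^*\tilde L$ and $\cL_\infty=x_\infty^*\tilde L$. These bundles are multiplicative in $L$.

\begin{lem}\label{l:line}
The bundles $\cL_0$ and $\cL_\infty$ descend to the coarse moduli space, and $\cL_0\cong\cL_\infty\otimes\ell^{L\cdot A}$.
\end{lem}

\begin{proof}
An automorphism of a stable map fixes the non-contracted component pointwise. It acts trivially on $\tilde L$ there, since $\tilde L$ is canonically $v^*L$ at a general point of that component. On each branch $\tilde L$ is holomorphically trivial, so its fibers are canonically identified with the fiber at the attaching point. Hence the automorphism acts trivially on $\cL_0$ and $\cL_\infty$.

Tensor $\tilde L$ with the pull-back of $\mathcal O_{\PP^1}(-(L\cdot A)\,\infty)$. The result has degree zero on all components. Its spaces of holomorphic sections therefore form a line bundle on the moduli space, which evaluation identifies with the fibers at $x_0$ and at $x_\infty$. The bundle $\mathcal O_{\PP^1}(\infty)$ is trivial along $0$ and equals $\ell^{-1}$ along $\infty$. This gives the isomorphism.
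\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}, except for its last sentence]
Fix equivariant line bundles $L_1,\dots,L_r$ and a power series $\phi\in E^*[[u,y_1,\dots,y_r]]$ of even degree. For $x\in E^*(P_0)$, define $\cC^\phi_{\cP}(q^{A'}x)$ in the same way as $\cC_{\cP}(q^{A'}x)$, but cap the class of $\Mbar_A(\cP)$ with the value of $\phi$ at
\begin{equation}\label{eq:insert}
y_i=c_1\big(\cL_{i,0}\otimes\ell^{L_i\cdot A'}\big)=c_1\big(\cL_{i,\infty}\otimes\ell^{L_i\cdot(A'+A)}\big).
\end{equation}
The two expressions agree by Lemma \ref{l:line}. These classes are pulled back from finite-dimensional projective spaces, so they are nilpotent and the cap product is defined. We extend $\cC^\phi_{\cP}$ term by term to $QE^*(P_0)$, and put $S^\phi_{\cP}=\sg^{-1}\cC^\phi_{\cP}$. We claim that
\begin{equation}\label{eq:gluephi}
S^{\psi\phi}_{\cP'\#\cP}=S^\psi_{\cP'}\circ S^\phi_{\cP}.
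\end{equation}

The definition of $\cL_0$ and $\cL_\infty$, and the proof that they descend, apply to the space $\Mbar_A$ in the proof of Theorem \ref{t:glue}. On \eqref{eq:chain}, the bundle $\cL_0$ is pulled back from the first factor and $\cL_\infty$ from the last. Include their classifying maps in $\theta$. Cap \eqref{eq:cobordism} with $\phi$, using the first expression in \eqref{eq:insert}, and with $\psi$, using the second. The first expression involves only the first factor and the incoming exponent of $q$. The second involves only the last factor and the outgoing exponent. So the result is $\cC^{\psi\phi}_{\cP'\#\cP}=\cC^\psi_{\cP'}\sg^{-1}\cC^\phi_{\cP}$, which proves \eqref{eq:gluephi}.

Write $S^\phi$ for $S^\phi_{\cP}$ when $\cP$ is constant, and define $\nabla_{L_i}=S^{y_i}$. The constant sections give the stated leading term. By \eqref{eq:gluephi}, $\phi\mapsto S^\phi$ is a ring homomorphism. So the $\nabla_{L_i}$ commute, and $S^\phi=\phi(u,\nabla_{L_1},\dots,\nabla_{L_r})$. Over each $B$, only finitely many terms of this series contribute to a given coefficient of $q$. Taking $\phi=y_1+_Ey_2$ gives the formula for tensor products. By \eqref{eq:insert}, $q^{-A}\nabla_{L_1}q^A=S^\phi$ for $\phi=y_1+_E[L_1\cdot A]_E(u)$, which is the Leibniz rule. Applying \eqref{eq:gluephi} with a constant family on either side gives
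\[
S_{\cP}\circ\nabla_{L_1}=S^{y_1}_{\cP}=\nabla_{L_1}\circ S_{\cP}.
\]

Finally, Lemma \ref{l:natural} holds with these insertions, by the same proof. So $\nabla_L$ is $E^*(B)$-linear and commutes with $\rho^*$ and $\rho_!$. Its exponents are sums of classes of holomorphic spheres in $M$. It therefore acts on $QE^*_{\hat K}(M)$ and commutes with each step of \eqref{eq:action}.
\end{proof}

\subsection{Ordinary cohomology}

\begin{prop}\label{p:compare}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $M$ be monotone and $E=H\mathbf k$ for a field $\mathbf k$, with any virtual class. Normalize the moment map so that $\omega_G$ is a positive multiple of $c_1^G$. Then for $K=T$, the substitution $q^A\mapsto q^{c_1^G(A)}$ turns $\cS$ into the action of \cite{GMP}.
\item Let $M$ be arbitrary and $E=H\Q$, with the usual virtual class. Then $\sg=\id$, and
\[
\nabla_L(q^Ax)=q^A\big(c_1(L)*x+(L\cdot A)\,ux\big),
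\]
where $*$ is the small equivariant quantum product.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose $J$ generically, as in \cite[\S3]{GMP}. The smooth sections form a regular open stratum of dimension $D$ without automorphisms. The image of its complement in $X=P_0\times_BP_\infty$ is covered by manifolds of dimension at most $D-2$. By \cite[Proposition 2.2]{Zin}, this image has an open neighborhood $O$ with $H_j(O)=0$ for $j>D-2$. The class of the pseudocycle is the unique element of $H_D(X)$ whose image in $H_D(X,O)$ is represented by the open stratum. After shrinking the chart, $C=\ev^{-1}(X\setminus O)$ consists of free points, so by (V3) the virtual class has the same image. Thus $\cC_{\cP}$ is the correlation map of \cite{GMP}. That map is the identity for the constant family \cite[\S3]{GMP}. So \eqref{eq:action} is their formula for the geometric cycle $(N_Q,a_Q)$.

(b) Let $\cP$ be constant and $A\ne0$. By Step 3 in the proof of Theorem \ref{t:glue}, $\fG_d$ is the family of spines over the stack of stable two-pointed weighted curves. By Step 4, we may pull back the chart of $\Mbar_A(\cP)$ from a chart for the space $\Mbar_{0,2}(A)$ of two-pointed stable maps to the fibers of $P_0\to B$. The projection between the two thickenings is proper with generic fiber $\PP^1$, and $\ev$ factors through it. So the rational virtual class pushes forward to zero, and $\sg=\id$.

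On a generic fiber $\ev_0^*L$ is trivial, and $x_0$ lies on a branch at exactly one point. The intersection with the corresponding divisor is transverse, and the branch has degree $L\cdot A$. So $\cL_0$ has degree $L\cdot A$ on the fiber, and $c_1(\cL_0)\cap[\Mbar_A(\cP)]$ pushes forward to $(L\cdot A)[\Mbar_{0,2}(A)]$. By the divisor axiom \cite{Hir}, this gives the coefficient of $q^A$ in $c_1(L)*x$. The Leibniz rule gives the remaining term.
\end{proof}

This completes the proofs of Theorems \ref{t:A} and \ref{t:B}.

\section{The need for a complex orientation}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{t:C}]
Suppose that $E$ is complex oriented. The operators $S_{\cP}$ commute with pull-back by Lemma \ref{l:natural}. Let $\bar\cP$ be the pull-back of $\cP$ under the reflection $z\mapsto1/\bar z$, which commutes with rotation. Then $\bar\cP\#\cP$ and $\cP\#\bar\cP$ are pull-backs of $\cP$ under fold maps, which are equivariantly null-homotopic relative to the poles. So both families are constant, and $S_{\bar\cP}$ is inverse to $S_{\cP}$ by Theorem \ref{t:glue}.

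Conversely, suppose that such isomorphisms exist for $G=S^1$ rotating $M=S^2$ with weight one. Let $B=\C\PP^n$, let $\ell$ be the tautological bundle, and let $\cP_n$ be the circle bundle of $\mathcal O(\infty)$ on $\PP^1_B$. Then $P_0=\C\PP^n\times S^2$, while $P_\infty$ is the fiberwise one-point compactification of $\ell^{-1}$. Choose $x\in QE^2(S^2)$ such that $S_{\cP_0}(x)$ is the standard generator of $\tilde E^2(S^2)$. Pull $x$ back to $P_0$, and let $y_n\in E^2(P_\infty)$ be the coefficient of $q^0$ in $S_{\cP_n}(x)$.

By naturality, the classes $y_n$ are compatible as $n$ varies, and they restrict to the generator on a fiber. By the Milnor exact sequence they come from a class on the sphere bundle over $\C\PP^\infty$. Subtract from it the pull-back of its restriction to the section at infinity. The result is a Thom class for a universal complex line bundle, which is a complex orientation of $E$.
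\end{proof}

We end with an example which shows that the factor $\sg^{-1}$ is needed even when $M$ is monotone.

\begin{example}\label{e:P1}
Let $M=\PP^1$ with its standard complex structure, let $B$ be a point, and let $A$ be the class of a line. For the constant family, $\Mbar_A(\cP)$ is regular and has no automorphisms. It is a smooth projective compactification of $PGL_2(\C)$. By (V3) its virtual class is its fundamental class. It is a rational variety, so its Todd genus is $1$. Hence the coefficient of $q^A$ in $\sg(1)$ has non-zero integral over $M$, both in $K$-theory and in $MU$. In these theories the uncorrected count of sections for the unit of the affine nil-Hecke algebra is not the identity.
\end{example}

\end{document}
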